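\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}

\title[Quasimodes on hypersurfaces of arbitrary type]{Semiclassical estimates of quasimodes on hypersurfaces of arbitrary type}
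\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a semiclassical pseudodifferential operator with real principal symbol $p$, and let $H=\{r=0\}$ be a hypersurface. Hassell and Tacy proved that localised $O(h)$ quasimodes of $P$ are $O(h^{-1/6})$ in $L^2(H)$ if the characteristic variety has positively curved fibres and $H$ is curved with respect to the flow.

We remove both hypotheses, in every dimension. The iterated Poisson brackets of $p$ and $r$ define a Newton polygon. If $d$ is its Newton distance, we prove the bound $h^{-1/2+1/(2d)-\eps}$, and we show that the exponent is optimal for every $H$ and every $p$ with $\partial_\xi p\ne0$. In terms of the two orders of tangency of $\{p=0\}$ and $\{r=0\}$ we obtain sharp bounds with no $\eps$. These also prove a conjecture of Greenleaf and Seeger on oscillatory integral operators with one-sided singularities of finite type. The proof is an induction on scales in a symbol calculus for the iterated commutators of $P$ and $r$.
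\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact manifold of dimension $n\ge2$, let $H\subset M$ be a compact smooth hypersurface, and let $P=P(h)$ be a semiclassical pseudodifferential operator on $M$ with real principal symbol $p(x,\xi)$. A \emph{quasimode} is a family $u=u(h)$ with $\norm u_{L^2}=1$ and $\norm{Pu}_{L^2}=O(h)$. The model case is $P=h^2\Delta-1$. We always take $u$ to be localised to a compact set $K\subset T^*M$ (Definition~\ref{localised}). Localisation alone gives $\norm u_{L^2(H)}\lesssim h^{-1/2}$. Our purpose is to find the best exponent for each pair $(P,H)$.

For the Laplacian, restriction estimates go back to Tataru \cite{Tat}, Burq, G\'erard and Tzvetkov \cite{BGT} and Hu \cite{Hu}. They were carried over to the semiclassical framework of Koch, Tataru and Zworski \cite{KTZ} by Tacy \cite{Tacy} and by Hassell and Tacy \cite{HT}. Let $r$ be a defining function for $H$, viewed as a function on $T^*M$, and put $\Sigma=\{p=r=0\}$. We write $H_f=\{f,\cdot\}$ for the Hamilton vector field of $f$. Admissibility is recalled in Definition~\ref{admissible}.

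\begin{thm}[\cite{Tacy,HT}]\label{known}
Let $p$ be admissible and $2\le q\le 2n/(n-1)$. Then $\norm u_{L^q(H)}\lesssim h^{-\frac{n-1}4+\frac{n-2}{2q}}$. If $H_pr$ and $H_p^2r$ have no common zero on $\Sigma$, then $\norm u_{L^q(H)}\lesssim h^{-\frac{n-1}3+\frac{2n-3}{3q}}$.
\end{thm}

At $q=2$ the exponents are $1/4$ and $1/6$. For admissible symbols in dimension two, Oh and Ryu \cite{OR} found the sharp exponent for every curve. More generally, the $L^2$ problem can be turned, as in \cite{HT}, into one about oscillatory integral operators in $n-1$ variables whose canonical relation drops rank by one. In one variable these are understood through the work of Phong and Stein \cite{PS}, Seeger \cite{See} and Greenblatt \cite{Gr}. In several variables sharp bounds are known when one projection is a fold (Comech \cite{Com}), when one projection has type at most three, and when both have type at most two (Greenleaf and Seeger \cite{GS1,GS2}). We know of no general sharp result for higher types.

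A \emph{word} is a finite string $I$ in the letters $1,2$ that ends in $12$. Its length is $|I|$. Its bidegree $\alpha(I)=(\alpha_1,\alpha_2)$ counts the occurrences of the two letters. Put
\[
p_1=p,\qquad p_2=r,\qquad p_{12}=\{p_1,p_2\},\qquad p_{iI}=\{p_i,p_I\}.
\]

\begin{defin}
The \emph{Newton polygon} $\Pi(z)$ at $z\in\Sigma$ is the convex hull of the quadrants $\alpha(I)+[0,\infty)^2$ for which $p_I(z)\ne0$. The \emph{Newton distance} is $d(z)=\inf\{s:(s,s)\in\Pi(z)\}\in[1,\infty]$.
\end{defin}

By the Leibniz rule $\Pi(z)$ does not depend on the choice of $r$. It is the analogue of the polygon of mixed types used in the plane in \cite{See} and \cite[\S3]{GS2}.

\begin{thm}\label{main}
Let $p$ be any real symbol, and let $d\ge1$ satisfy $d(z)\le d$ on $K\cap\Sigma$. Then every quasimode localised to $K$ satisfies, for every $\eps>0$,
\[
\norm u_{L^2(H)}\lesssim h^{-\frac12+\frac1{2d}-\eps}.
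\]
Conversely, let $z_0\in\Sigma$ with $\partial_\xi p(z_0)\neq0$, and let $\gamma<\frac12-\frac1{2d(z_0)}$. Then there is a quasimode, localised to any given neighbourhood of $z_0$, with $h^\gamma\norm u_{L^2(H)}\to\infty$.
\end{thm}

Two kinds of bracket have a direct geometric meaning. The functions $H_p^ir$ measure the contact of bicharacteristics with $H$. The functions $H_r^ip$ measure the contact of the fibres of $\{p=0\}$ with lines conormal to $H$. In terms of these there is no loss.

\begin{thm}\label{endpoint}
Let $2\le j,k\le\infty$. Suppose that at each point of $K\cap\Sigma$ some $H_p^ir$ with $1\le i\le j$ is nonzero, and some $H_r^ip$ with $1\le i\le k$ is nonzero. An infinite value of $j$ or $k$ means that the corresponding condition is dropped. Then
\[
\norm u_{L^2(H)}\lesssim h^{-\gamma(j,k)},\qquad \gamma(j,k)=\frac{(j-1)(k-1)}{2(jk-1)},
\]
with $\gamma$ extended by continuity to infinite arguments.
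\end{thm}

The exponents of Theorem~\ref{known} are $\gamma(\infty,2)=1/4$ and $\gamma(2,2)=1/6$. Admissible symbols have $k=2$, and we obtain the following extension of \cite{OR} to all dimensions. Its case $q=2$ can also be deduced from \cite{Com}.

\begin{cor}\label{Lq}
Let $p$ be admissible and satisfy the first condition of Theorem~\ref{endpoint} with $j<\infty$. Then
\[
\norm u_{L^q(H)}\lesssim h^{-\frac1{2j-1}\left(\frac{(n-1)j}2-\frac{(n-2)j+1}q\right)},\qquad 2\le q\le\frac{2n}{n-1}.
\]
This bound is attained if $H_p^ir=0$ for all $1\le i<j$ at some point of $\Sigma$ interior to $K$.
\end{cor}

Now let $T_hf(x)=\int_{\R^n}e^{i\Phi(x,y)/h}\beta(x,y)f(y)\,dy$, where $\Phi$ is real and smooth, $\beta\in C_c^\infty(\R^{2n})$, and $\Phi_{xy}$ has rank at least $n-1$ on $\supp\beta$. Let $\pi_L=(x,\Phi_x)$ and $\pi_R=(y,\Phi_y)$. Such a map has \emph{type at most} $\ell$ if, at each point, $V^i\det\Phi_{xy}\ne0$ for some $0\le i\le\ell$. Here $V$ is a nonvanishing vector field lying in the kernel of its differential on the singular set \cite[\S2.1]{GS2}.

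\begin{cor}\label{osc}
If $\pi_R$ and $\pi_L$ have types at most $j-1$ and $k-1$ on $\supp\beta$, where $2\le j,k\le\infty$, then $\norm{T_h}_{L^2\to L^2}\lesssim h^{n/2-\gamma(j,k)}$.
\end{cor}

In particular $\norm{T_h}\lesssim h^{\frac{n-1}2+\frac1{2\ell+2}}$ if one projection has type at most $\ell$. This was conjectured for $\ell>3$ in \cite[\S4]{GS2}. If both have type at most $\ell$, then $\norm{T_h}\lesssim h^{\frac{n-1}2+\frac1{\ell+2}}$.

\begin{remark}
We do not know whether $\eps$ can always be removed from Theorem~\ref{main}. Proposition~\ref{pair} removes it for a class of polygons somewhat larger than that of Theorem~\ref{endpoint}. We make no claim about sharp $L^q$ bounds, $q>2$, for symbols that are not admissible.
\end{remark}

The proof does not decompose an oscillatory kernel. We treat the iterated commutators of $P$ and $r$ as almost commuting variables and cut off in those. Several ingredients are borrowed. Approximation by a free nilpotent algebra is due to Rothschild and Stein \cite{RS}, and quantisation by the exponential map follows Howe \cite{Ho} and Melin \cite{Me}. Two-parameter scaling of commutators is central in Tao and Wright \cite{TW}. The passage from two-sided to one-sided conditions by a $TT^*$ argument is due to Greenleaf and Seeger \cite{GS1,GS2}.

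\section{Semiclassical Analysis}\label{semi}

We use the Weyl quantisation $a^w$, with the composition formula, $L^2$ boundedness and Egorov's theorem as in \cite{Zw}. We write $a\in S$ if every derivative of $a$ is bounded, uniformly in $h$ and in all other parameters. For self-adjoint $A$ we put $\ang A=(1+A^2)^{1/2}$.

\begin{defin}\label{localised}
The family $u$ is \emph{localised to} $K$ if $u=\chi(x,hD)u+O_{C^\infty}(h^\infty)$ for some $\chi\in C_c^\infty(T^*M)$ supported in $K$.
\end{defin}

\begin{defin}\label{admissible}
The symbol $p$ is \emph{admissible} if $\partial_\xi p\ne0$ wherever $p=0$, and each hypersurface $\{\xi:p(x,\xi)=0\}$ has definite second fundamental form.
\end{defin}

All the upper bounds come from one estimate, in which $p$ and $r$ play symmetric roles. Let $p_1,p_2\in S$ be any real symbols on $\R^{2n}$ such that
\[
\{p_1,p_2\}=\sigma c_{12},\qquad c_{12}\in S,\qquad h\le\sigma\le1.
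\]
Put $c_{iI}=\{p_i,c_I\}$, $A_i=p_i^w/h$ and $\Lambda_0=\sigma/h$. Let $\chi\in S$ be supported in a fixed compact set. Call $I$ \emph{elliptic} if $|c_I|\ge c_0$ on $\supp\chi$, where $c_0>0$ is fixed. We estimate
\[
\cE=\norm{\ang{A_1}^{-1}\chi^w\ang{A_2}^{-1}}_{L^2\to L^2}.
\]

\begin{prop}\label{pair}
The following bounds hold uniformly in $h$ and $\sigma$.
\begin{itemize}
\item[(i)] If $12$ is elliptic, then $\cE\lesssim\Lambda_0^{-1/2}$.
\item[(ii)] Suppose that $I_1,I_2$ are elliptic and that some point of the segment $[\alpha(I_1),\alpha(I_2)]$ has both coordinates at most $d$. Then $\cE\lesssim\Lambda_0^{-\frac1{2d}+\eps}$ for every $\eps>0$.
\item[(iii)] Suppose also that $I_i$ begins with the letter $i$, for $i=1,2$, and that the segment has finite negative slope and contains $(d,d)$ in its interior. Then $\cE\lesssim\Lambda_0^{-\frac1{2d}}$.
\item[(iv)] If $\sigma=1$ and $|H_{p_1}^jp_2|\ge c_0$ on $\supp\chi$, then $\cE\lesssim h^{\frac1{2j}}$.
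\end{itemize}
\end{prop}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{main} and~\ref{endpoint}]
By a partition of unity it suffices to estimate $\chi^wu$, with $\chi$ real and supported near a point $z_0\in K$. Use coordinates $x=(y,r)$. Take $\tilde\chi\in C_c^\infty$ equal to $1$ near $\supp\chi$, take $p_1,p_2\in S$ equal to $p,r$ near $\supp\tilde\chi$, and let $\sigma=1$.

For $g\in L^2(\R^{n-1})$ put $u_1=\tilde\chi^wu$ and $u_2=\tilde\chi^w(g\otimes\delta_0)$. Then $\norm{\ang{A_1}u_1}\lesssim1$. An operator with compactly supported symbol maps $g\otimes\delta_0$ to a function of norm $O(h^{-1/2}\norm g)$. Since $r(g\otimes\delta_0)=0$, it follows that $\norm{\ang{A_2}u_2}\lesssim h^{-1/2}\norm g$. Now $\ang{\chi^wu,g\otimes\delta_0}=\ang{u_1,\chi^wu_2}+O(h^\infty)\norm g$, so
\[
\norm{\chi^wu}_{L^2(H)}\lesssim h^{-1/2}\cE+O(h^\infty).
\]
Always $\cE\lesssim1$, and $\cE\lesssim h$ by ellipticity if $z_0\notin\Sigma$. If $z_0\in\Sigma$ and $d(z_0)<\infty$, the point $(d(z_0),d(z_0))$ dominates a convex combination of two vertices of $\Pi(z_0)$, possibly equal. So (ii) gives Theorem~\ref{main}.

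For Theorem~\ref{endpoint} we claim that
\begin{equation}\label{Ejk}
\cE\lesssim h^{\frac12-\gamma(j,k)}.
\end{equation}
If $p_{12}(z_0)\ne0$, use (i). Otherwise, as $\gamma$ is increasing in each variable, we may replace finite values of $j$ and $k$ by the exact orders of vanishing at $z_0$. If both are finite, the words $1\cdots112$ and $2\cdots212$ of bidegrees $(j,1)$ and $(1,k)$ are elliptic, and (iii) applies with $d=(jk-1)/(j+k-2)$. If exactly one is finite, use (iv), exchanging $p_1$ and $p_2$ if necessary. If neither is, \eqref{Ejk} is trivial.
\end{proof}

\begin{proof}[Proof of the upper bound in Corollary~\ref{Lq}]
Let $\nu$ be dual to $r$. At a point of $\Sigma$ where $\partial_\nu p=0$, the vector $\partial_\nu$ is tangent to the fibre of $\{p=0\}$, so $\partial_\nu^2p\ne0$. Hence Theorem~\ref{endpoint} applies with $k=2$. Interpolate with the case $q=2n/(n-1)$ of Theorem~\ref{known}.
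\end{proof}

\begin{proof}[Proof of Corollary~\ref{osc}]
Localise, and choose coordinates $x=(x',t_1)$, $y=(y',t_2)$ with $\Phi_{x'y'}$ invertible. Let $\tau_i$ be dual to $t_i$. Define functions of $(x',t_1,t_2)\in\R^{n+1}$ by
\[
u_1=h^{-\frac{n-1}2}\int e^{i\Phi/h}\beta f(y',t_2)\,dy',\qquad u_2=g(x',t_1)\beta_0(t_2),
\]
where $\beta_0\in C_c^\infty$ equals $1$ on $\supp\beta$. Then $\ang{T_hf,g}=h^{\frac{n-1}2}\ang{u_1,u_2}$.

Define $a$ locally by $a(x',t_1,t_2,\Phi_{x'})=\Phi_{t_1}$, and put $p_1=\tau_1-a$, $p_2=\tau_2$. The $L^2$ bound for nondegenerate oscillatory integral operators gives $\norm{u_1}+\norm{A_1u_1}\lesssim\norm f$. Clearly $\norm{u_2}+\norm{A_2u_2}\lesssim\norm g$. The function $u_1$ is microlocalised in all variables except $\tau_2$, and $u_2$ is microlocalised at $\tau_2=0$. We may therefore insert a cutoff $\chi^w$ of small support in $\ang{u_1,u_2}$, and cut off $u_i$ and $p_i$ outside a neighbourhood of $\supp\chi$. This gives $\norm{T_h}\lesssim h^{\frac{n-1}2}\cE+O(h^\infty)$.

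Identify $(x,y)$ with $(x,t_2,\xi'=\Phi_{x'})$. Differentiating the identity that defines $a$ shows that
\[
\{p_1,p_2\}=\partial_{t_2}a=\det\Phi_{xy}/\det\Phi_{x'y'}.
\]
It also shows that $H_{p_1}$ and $H_{p_2}$ act on functions of $(x,y)$ as
\[
\partial_{t_1}-(\Phi_{y'x'}^{-1}\Phi_{y't_1})\cdot\partial_{x'}\qquad\text{and}\qquad\partial_{t_2}-(\Phi_{x'y'}^{-1}\Phi_{x't_2})\cdot\partial_{y'}.
\]
These are kernel fields for $\pi_R$ and $\pi_L$. So \eqref{Ejk} applies.
\end{proof}

\section{Evolution estimates}

In the next two lemmas $A$ and $B$ are bounded self-adjoint operators on a Hilbert space.

\begin{lem}\label{average}
For $T$ bounded and $\delta>0$,
\[
\norm{T\ang{\delta A}^{-1}}^2\lesssim\frac1\delta\norm{\int_0^\delta e^{itA}T^*Te^{-itA}\,dt}\le\frac1\delta\int_{-\delta}^\delta\norm{Te^{itA}T^*}dt.
\]
\end{lem}

\begin{proof}
For $0\le t\le\delta$ we have $\norm{Tv}\le\norm{Te^{-itA}v}+\int_0^\delta\norm{Te^{-isA}Av}ds$. Averaging in $t$ and using Cauchy--Schwarz gives the first inequality. The second is the $TT^*$ argument and Schur's test for the map $v\mapsto(Te^{-itA}v)_{0\le t\le\delta}$.
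\end{proof}

\begin{lem}\label{nondeg}
Let $\Lambda\ge1$ and fix $0<c\le1$. For $\Lambda^{-1}\le|s|\le c$ put
\[
C_s=(s\Lambda)^{-1}(e^{-isB}Ae^{isB}-A).
\]
Let $\cG_0\subset\dots\subset\cG_4$ be sets of operators of norm $O(1)$. Suppose that for all $G\in\cG_l$, $l\le3$, and all such $s$,
\[
[A,G]\in\cG_{l+1}+O(\Lambda^{-1}),\qquad G\in C_s\cG_{l+1}+O(\Lambda^{-1}).
\]
Then $\norm{\ang B^{-1}G\ang A^{-1}}\lesssim\Lambda^{-1/2}$ for $G\in\cG_0$.
\end{lem}

\begin{proof}
Let $k_s(m,l)$ be the supremum of $\norm{\ang A^{-m}G^*e^{isB}G'\ang A^{-m}}$ over $G,G'\in\cG_l$. Write $G'=C_sG''+O(\Lambda^{-1})$ and use
\[
e^{isB}C_s=(s\Lambda)^{-1}(Ae^{isB}-e^{isB}A).
\]
Commuting the factors $A$ outwards gives $k_s(m,l)\lesssim|s\Lambda|^{-1}k_s(m-1,l+2)+\Lambda^{-1}$. Hence $k_s(2,0)\lesssim\ang{s\Lambda}^{-2}+\Lambda^{-1}$ for $|s|\le c$, the range $|s|<\Lambda^{-1}$ being trivial. Lemma~\ref{average} now gives $\norm{\ang A^{-2}G^*\ang B^{-1}}^2\lesssim\Lambda^{-1}$.

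The hypotheses are unchanged if a constant is subtracted from $A$. Since $\ang A^{-2}\lesssim\sum_{m\in\mathbb Z}\ang m^{-2}\ang{A-m}^{-4}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pair}(i)]
Take $A=A_1$, $B=A_2$ and $\Lambda=\Lambda_0$. Since $\sigma\ge h$, we have $i[A,B]=\Lambda(c_{12}+O_S(h))^w$. The operator $C_s$ is the mean of $\Lambda^{-1}e^{-itB}i[A,B]e^{itB}$ over $t$ between $0$ and $s$. By Egorov's theorem its symbol is $c_{12}+O_S(|s|+h)$, which is elliptic on $\supp\chi$ for small $s$ and $h$. Apply Lemma~\ref{nondeg}, letting $\cG_l$ consist of the operators whose symbols are supported in $\supp\chi$ and lie in a suitable bounded subset of $S$. All errors are $O(h)$, and $h\le\Lambda^{-1}$.
\end{proof}

\begin{proof}[Proof that (i) and (iii) imply (iv)]
We may assume $j\ge2$. Put $p^s=p_1\circ\exp(sH_{p_2})$. By Egorov's theorem $e^{isA_2}A_1e^{-isA_2}=(p^s)^w/h+O(1)$. So Lemma~\ref{average} gives, for small fixed $c$,
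\[
\cE^2\lesssim h+\int_{-c}^c\norm{\ang{A_1}^{-1}\chi_s^w\ang{(p^s)^w/h}^{-1}}ds,
\]
where $\chi_s\in S$ is supported in $\supp\chi$.

We have $\{p_1,p^s\}=-s(H_{p_1}^2p_2+O_S(|s|))$ and $H_{p^s}=H_{p_1}+O(|s|)$. For $h\le|s|\le c$ apply the proposition to the pair $(p_1,p^s)$ with $\sigma=|s|$. If $j=2$, the word $12$ is elliptic. If $j\ge3$, the words $1\cdots112$ and $2\cdots212$ of length $j$ are elliptic, and (iii) applies with $d=j/2$. In both cases the integrand is $O((h/|s|)^{1/j})$. Hence $\cE^2\lesssim h^{1/j}$.
\end{proof}

\section{Commutator calculus}\label{calculus}

Fix $N\ge2$. Let $\mathfrak g$ be the free nilpotent Lie algebra of step $N$ on generators $X_1,X_2$, and let $\circ$ be its Baker--Campbell--Hausdorff product. Put $X_{12}=[X_1,X_2]$ and $X_{iI}=[X_i,X_I]$. The $X_I$ with $|I|\le N$ span $\mathfrak n=[\mathfrak g,\mathfrak g]$, and we fix a basis among them.

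Let $Z_1,Z_2$ be bounded self-adjoint operators. Put $Z_{12}=i[Z_1,Z_2]$ and $Z_{iI}=i[Z_i,Z_I]$, and suppose that
\[
\norm{Z_I}\le\kappa\qquad\text{for }N<|I|\le2N.
\]
The linear relations among the $X_I$, $|I|\le N$, hold in every Lie algebra. So there is a linear map $Z$ on $\mathfrak g$ with $Z(X_i)=Z_i$ and $Z(X_I)=Z_I$. By the Jacobi identity,
\begin{equation}\label{hom}
i[Z(Y),Z(W)]=Z([Y,W])+O(\kappa|Y||W|).
\end{equation}
Put $U(Y)=e^{iZ(Y)}$.

\begin{lem}\label{group}
Up to errors of norm at most $C\kappa(1+|Y|+|W|)^C$, where $C=C(N)$,
\begin{align}
U(Y)Z(W)U(-Y)&=Z(e^{\ad Y}W),\label{conj}\\
\partial_sU((sW)\circ Y)&=iZ(W)U((sW)\circ Y)\qquad(0\le s\le1),\label{deriv}\\
U(W)U(Y)&=U(W\circ Y).\label{prod}
\end{align}
\end{lem}

\begin{proof}
For \eqref{conj}, differentiate $U(sY)Z(e^{-s\ad Y}W)U(-sY)$ in $s$ and use \eqref{hom}. For a smooth path $Y(s)$, Duhamel's formula and \eqref{conj} give
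\[
\partial_sU(Y(s))=iZ\Big(\int_0^1e^{t\ad Y(s)}Y'(s)\,dt\Big)U(Y(s))
\]
up to such an error. If $Y(s)=(sW)\circ Y$, the integral equals $W$, by the formula for the differential of the exponential map. This is \eqref{deriv}. Differentiating $U(-sW)U((sW)\circ Y)$ then gives \eqref{prod}.
\end{proof}

For $\lambda\in\mathfrak n^*$ write $\lambda_I=\lambda(X_I)$. If $\psi(\lambda)=\int_{\mathfrak n}\hat\psi(Y)e^{i\lambda(Y)}dY$ is in $C_c^\infty(\mathfrak n^*)$, define
\[
\Op(\psi)=\int_{\mathfrak n}\hat\psi(Y)U(Y)\,dY.
\]
Then $\Op(\psi)^*=\Op(\bar\psi)$. Let $V_i$ be the linear vector field on $\mathfrak n^*$ with $V_i\lambda_I=\lambda_{iI}$. Along its orbits each $\lambda_I$ is a polynomial of degree less than $N$.

The quantisation involves no choice of scale, so partitions of unity are exact. Its composition properties hold on the following scales. Here and in Section~\ref{induction}, words have length at most $N$, and $\alpha,\beta$ range over pairs of positive integers with sum at most $N$.

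\begin{defin}\label{box}
A \emph{box} $\bb=(\mu,\delta,\Lambda)$ of \emph{excess} $\vartheta\ge1$ consists of numbers $\mu_\alpha\ge1$, $\delta_1,\delta_2\in(0,1]$ and $1\le\Lambda\le\kappa^{-1}$ such that
\begin{equation}\label{boxineq}
\delta_i\mu_{\alpha+e_i}\le\mu_\alpha,\qquad\Lambda\mu_{\alpha+\beta}\le\mu_\alpha\mu_\beta,\qquad\delta^\alpha\mu_\alpha\le\vartheta\Lambda,
\end{equation}
where $e_1=(1,0)$ and $e_2=(0,1)$. Write $\mu_I=\mu_{\alpha(I)}$ and $\delta^I=\delta^{\alpha(I)}$. Fix $R\ge3$. A symbol $\psi$ is \emph{adapted} to $\bb$ if $|\lambda_I|\le R\mu_I$ for all $I$ on its support.
\end{defin}

Derivatives of adapted symbols are always measured in the coordinates $\lambda_I/\mu_I$. By the first inequality in \eqref{boxineq}, $\delta_iV_i$ has bounded coefficients in these coordinates.

\begin{lem}\label{calc}
There is $m_0=m_0(N)$ such that the following hold, with constants depending only on $N$ and $R$, for adapted $\psi,\phi$ of $C^{m_0}$ norm at most $1$.
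\begin{itemize}
\item[(a)] $\norm{\Op(\psi)}\lesssim1$ and $\Op(\psi)\Op(\phi)=\Op(\psi\phi)+O(\Lambda^{-1})$.
\item[(b)] $i[Z_i,\Op(\psi)]=\Op(V_i\psi)+O(\kappa)$, and for $|t|\le\delta_i$,
\[
e^{itZ_i}\Op(\psi)e^{-itZ_i}=\Op(\psi\circ e^{tV_i})+O(\kappa).
\]
\item[(c)] Let $W$ be a bounded combination of the $X_I/\mu_I$. Then
\[
Z(W)\Op(\psi)=\Op\big(\lambda(W)\psi+\Lambda^{-1}D\psi\big)+O(\kappa),
\]
and $\norm{\Op(D\psi)}\lesssim1$. Here $D$ is a differential operator of bounded order, with polynomial coefficients of bounded degree and size. The same holds for $\Op(\psi)Z(W)$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(d)] If $\psi$ is real and adapted and $|\psi|\le\tau$, then $\norm{\Op(\psi)}\le C\tau+C'\Lambda^{-1/2}$. Here $C=C(N,R)$, while $C'$ depends also on $\tau>0$ and on a bound for the $C^{m_0}$ norm of $\psi$.
\end{itemize}
\end{lem}

\begin{proof}
Use the coordinates $Y=\sum Y_IX_I/\mu_I$ on $\mathfrak n$. In them $\hat\psi$ and its derivatives decay to any given order if $m_0$ is large. This gives $\norm{\Op(\psi)}\lesssim1$. Since $\mu_I\ge1$, it also absorbs the polynomial factors in Lemma~\ref{group}.

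By the second inequality in \eqref{boxineq}, the structure constants of $\mathfrak n$ are $O(\Lambda^{-1})$ in these coordinates. Let $\circ_t$ be the product belonging to the bracket $t[\cdot,\cdot]$, $0\le t\le1$. It preserves Lebesgue measure, and $W\circ_tY=W+Y+t\Lambda^{-1}Q(t,W,Y)$, where $Q$ is a polynomial with bounded coefficients. Put
\[
k_t(Y)=\int\hat\psi(W)\hat\phi((-W)\circ_tY)\,dW.
\]
By \eqref{prod}, $\Op(\psi)\Op(\phi)=\int k_1U+O(\kappa)$. Also $\Op(\psi\phi)=\int k_0U$ and $\norm{\partial_tk_t}_{L^1}\lesssim\Lambda^{-1}$. This proves (a).

By \eqref{deriv} and its adjoint, $i[Z_i,U(Y)]$ is the derivative of $U(e^{t\ad X_i}Y)$ at $t=0$, up to an error as in Lemma~\ref{group}. With \eqref{prod} this gives (b).

For (c), use \eqref{deriv} at $s=0$ and integrate by parts. The vector field $\partial_s((sW)\circ Y)|_{s=0}$ is divergence free, and it equals $W$ plus $\Lambda^{-1}$ times a polynomial field.

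For (d), let $\omega$ be a standard real cutoff equal to $1$ on $\{|\lambda_I|\le R\mu_I\}$, and put $\phi=\omega(4\tau^2-\psi^2)^{1/2}$. By (a), with a larger $R$, we have $\Op(\psi)^2+\Op(\phi)^2=4\tau^2\Op(\omega)^2+O(\Lambda^{-1})$. Since $\Op(\phi)^2\ge0$, the claim follows.
\end{proof}

\section{Induction on scales}\label{induction}

Let $m=m_0+4$, and let $\norm\psi_\bb$ be the $C^m$ norm of a symbol adapted to $\bb$. Put
\[
\cN(\bb,\psi)=(\delta_1\delta_2)^{1/2}\norm{\ang{\delta_1Z_1}^{-1}\Op(\psi)\ang{\delta_2Z_2}^{-1}}.
\]
We compare this with the largest area of a rectangle of times on which all commutators are harmless:
\[
\cA(\psi)=\sup\big\{t_1t_2:\ t\in(0,1]^2,\text{ and some }\lambda\in\supp\psi\text{ has }t^I|\lambda_I|\le1\text{ for all }I\big\}.
\]

\begin{prop}\label{local}
For every $\eps>0$ there is $C=C(\eps,N,R)$ such that
\[
\cN(\bb,\psi)\le C\Lambda^\eps\big(\vartheta\cA(\psi)\big)^{1/2}\norm\psi_\bb
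\]
for every box $\bb$ of excess $\vartheta$ and every $\psi$ adapted to $\bb$.
\end{prop}

\begin{proof}
Normalise $\norm\psi_\bb=1$. The choice $t=(\delta_1/(R\vartheta\Lambda),\delta_2)$ shows that
\begin{equation}\label{trivial}
\delta_1\delta_2/\Lambda\le R\vartheta\cA(\psi).
\end{equation}
With Lemma~\ref{calc}(a) this proves the proposition for bounded $\Lambda$. Let $L$ be a large integer, to be fixed at the end, and assume that $\Lambda$ is large in terms of $L$. Constants depend on $L$ only where this is indicated.

\emph{Step 1: a partition of unity.} A \emph{state} is a pair $s=(\delta_s,\Lambda_s)$. The initial state is $(\delta,\Lambda)$. Put
\[
y_I^s=\frac{\delta_s^I\lambda_I}{\vartheta\Lambda_s},\qquad F_0^s=(y_{12}^s)^2,\qquad F_i^s=\sum_{|I|<N}(y_{iI}^s)^2\quad(i=1,2).
\]
Fix a smooth $\theta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. From each state there are four moves. Their weights are functions of $\lambda$ with sum $1$:
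\[
\begin{array}{ll}
\text{stop}&1-\theta(F_0^s),\\[2pt]
\text{halve }\delta_{s,1}&\theta(F_0^s)(1-\theta(F_1^s)),\\[2pt]
\text{halve }\delta_{s,2}&\theta(F_0^s)\theta(F_1^s)(1-\theta(F_2^s)),\\[2pt]
\text{halve }\Lambda_s&\theta(F_0^s)\theta(F_1^s)\theta(F_2^s).
\end{array}
\]
A \emph{path} starts at the initial state and ends at the first stop or after $L$ moves. Its weight is the product of the weights of its moves. The weights of all paths sum to $1$. We discard the paths whose weight vanishes on $\supp\psi$.

On the support of $\psi$ times the weight of a path,
\begin{equation}\label{invariant}
|y_I^s|\le R\quad\text{for all $I$ and all states $s$ on the path.}
\end{equation}
Indeed, this holds initially by \eqref{boxineq}. Halving $\delta_{s,i}$ at least halves every $y_I^s$. Halving $\Lambda_s$ requires all $|y_I^s|\le\sqrt2$, and doubles them.

Halving $\delta_{s,i}$ requires $F_i^s\ge1$, so only boundedly many such moves can occur in succession. Hence the final state $(\delta',\Lambda')$ of a path that does not stop satisfies
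\begin{equation}\label{progress}
2^{-L}\Lambda\le\Lambda'\le2^{1-cL}\Lambda,\qquad c=c(N,R)>0.
\end{equation}

\emph{Step 2: paths that stop.} Let $\psi_0$ be $\psi$ times the total weight of these paths, and suppose $\psi_0\neq0$. On its support,
\[
|\lambda_{12}|\ge2^{-L}\vartheta\Lambda/(\delta_1\delta_2)\ge2^{-L}\mu_{12}.
\]
In particular $\Lambda_*=\delta_1\delta_2\mu_{12}\ge2^{-L}\Lambda/R$. We apply Lemma~\ref{nondeg} with $A=\delta_1Z_1$ and $B=\delta_2Z_2$. By \eqref{conj}, for $\Lambda^{-1}\le|t|\le1$,
\[
C_t=\frac{\Lambda_*}\Lambda Z(W_t)+O(\kappa),\qquad W_t=\frac1{\mu_{12}}\sum_{l\ge0}\frac{(-t\delta_2)^l}{(l+1)!}(\ad X_2)^lX_{12}.
\]
By \eqref{boxineq}, $W_t$ is a bounded combination of the $X_I/\mu_I$, and $\lambda(W_t)=\lambda_{12}/\mu_{12}+O(|t|)$ on $\supp\psi_0$. So we may divide by $\lambda(W_t)$ there, when $|t|$ is small in terms of $L$.

Let $\cG_l$ consist of the $\Op(\phi)$ with $\supp\phi\subset\supp\psi_0$ and with $C^{m-l}$ norm below a suitable constant depending on $l$ and $L$. Lemma~\ref{calc}(b),(c) verifies the hypotheses of Lemma~\ref{nondeg}. Taking adjoints, we obtain
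\begin{equation}\label{stopped}
\cN(\bb,\psi_0)\le C_L(\delta_1\delta_2/\Lambda)^{1/2}.
\end{equation}

\emph{Step 3: smaller boxes.} To each remaining path attach $\bb'=(\mu',\delta',\Lambda')$, where $\mu'_\alpha$ is the least of $\mu_\alpha$ and the numbers $\vartheta\Lambda_s\delta_s^{-\alpha}$, with $s$ ranging over the states of the path.

This is a box of excess $\vartheta$. Clearly $\mu'_\alpha\ge1$, and the first and third inequalities in \eqref{boxineq} hold. For the second, let $T$ and $T'$ be the terms of the minimum that realise $\mu'_\alpha$ and $\mu'_\beta$. If both are $\mu$, use \eqref{boxineq} for $\bb$. Otherwise we may suppose that $T'$ comes from a state $s$, and that $T$ is $\mu$ or comes from a state no later than $s$. Then
\[
\mu'_{\alpha+\beta}\le T_{\alpha+\beta}\le T_\alpha\delta_s^{-\beta}=\mu'_\alpha\mu'_\beta/(\vartheta\Lambda_s)\le\mu'_\alpha\mu'_\beta/\Lambda'.
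\]

Put two paths in the same group if they have the same box and if, for $i=1,2$, they halve $\delta_{s,i}$ for the last time at the same state (or never). There are $O(L^C)$ groups. Let $\psi'$ be $\psi$ times the total weight of a group. By \eqref{invariant}, $\psi'$ is adapted to $\bb'$. We claim that
\begin{equation}\label{seminorm}
\norm{\psi'}_{\bb'}\lesssim L^m.
\end{equation}
The symbol $\psi$, and the weight of each move of a path in the group, have bounded derivatives in the coordinates $\lambda_I/\mu'_I$. In the Leibniz formula at most $m$ of the $L$ moves are differentiated, and these can be chosen in $O(L^m)$ ways. Bound the differentiated factors by a constant, and sum over all paths, from the last move backwards. Each undifferentiated move contributes at most $1$ to this sum, and each differentiated move contributes $O(1)$. This proves \eqref{seminorm}.

\emph{Step 4: the gain from shrinking $\delta_i$.} Fix a group, and let $\omega$ be the standard cutoff for $\bb$. If $\delta'_i=\delta_i$, put $\chi_i=\omega$. Otherwise let $s$ be the state at which $\delta_{s,i}$ is halved for the last time, so that $\delta_{s,i}=2\delta'_i$, and put
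\[
\chi_i=\omega\,\big(1-\theta(2F_i^s)\big)\prod_I\theta(|y_I^s|/R).
\]
Then $\chi_i=1$ on $\supp\psi'$ and $|\chi_i|+|\delta'_iV_i\chi_i|\lesssim1$. All derivatives of $\chi_i$ on the scale of $\bb$ are $O_L(1)$.

An orbit segment of $V_i$ of duration $\delta_i$ spends time $O(\delta'_i)$ in $\supp\chi_i$. This is trivial if $\delta_i'=\delta_i$. Otherwise, at each point of $\supp\chi_i$ there is a word $I$ with
\[
|y_I^s|\le2R,\qquad|V_iy_I^s|=|y_{iI}^s|/(2\delta'_i)\gtrsim1/\delta'_i.
\]
Along the orbit $y_I^s$ is a polynomial of degree less than $N$, so its variation on the set where $|y_I^s|\le2R$ is at most $4RN$. This proves the assertion.

Let $\phi$ be $\chi_i$ or $\delta'_iV_i\chi_i$. By Lemma~\ref{calc}(a),(b) in the box $\bb$, with a larger $R$,
\[
\frac1{\delta_i}\int_0^{\delta_i}e^{itZ_i}\Op(\phi)^2e^{-itZ_i}dt=\Op\Big(\frac1{\delta_i}\int_0^{\delta_i}\phi^2\circ e^{tV_i}dt\Big)+O_L(\Lambda^{-1}).
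\]
The symbol on the right is $O(\delta'_i/\delta_i)$, and $\delta_i'/\delta_i\ge2^{-L}$. As $\Lambda$ is large, Lemma~\ref{calc}(d) bounds the operator by $O(\delta'_i/\delta_i)$, and also gives $\norm{\Op(\chi_i)}\lesssim1$. By Lemma~\ref{average},
\[
\norm{\Op(\phi)\ang{\delta_iZ_i}^{-1}}\lesssim(\delta'_i/\delta_i)^{1/2}.
\]
Commuting $\delta'_iZ_i$ past $\Op(\chi_i)$ with Lemma~\ref{calc}(b), we conclude that
\begin{equation}\label{gain}
\norm{\ang{\delta'_iZ_i}\Op(\chi_i)\ang{\delta_iZ_i}^{-1}}\lesssim(\delta'_i/\delta_i)^{1/2}.
\end{equation}

\emph{Step 5: conclusion.} By Lemma~\ref{calc}(a),
\[
\Op(\psi')=\Op(\chi_1)\Op(\psi')\Op(\chi_2)+O_L(\Lambda^{-1}).
\]
Combining this with \eqref{gain}, \eqref{stopped} and \eqref{trivial} gives
\[
\cN(\bb,\psi)\le C\sum_{\text{groups}}\cN(\bb',\psi')+C_L\big(\vartheta\cA(\psi)\big)^{1/2}.
\]
Suppose that the proposition holds with constant $C_*$ for all boxes whose third entry is at most $\Lambda/2$. Since $\cA(\psi')\le\cA(\psi)$, \eqref{progress} and \eqref{seminorm} give
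\[
\cN(\bb,\psi)\le\big(CL^C2^{-c\eps L}C_*+C_L\big)\Lambda^\eps\big(\vartheta\cA(\psi)\big)^{1/2}.
\]
Fix $L$ so large that $\Lambda'\le\Lambda/2$ and $CL^C2^{-c\eps L}\le1/2$. Then take $C_*\ge2C_L$, large enough to cover bounded $\Lambda$. This closes the induction.
\end{proof}

\section{The Newton polygon}

We now prove parts (ii) and (iii) of Proposition~\ref{pair}. We may assume that $\Lambda_0$ is large. Fix an integer $l\ge|I_1|,|I_2|$, and then take $N$ much larger than $l$. Put
\[
\eta=\Lambda_0^{-3/N},\qquad Z_i=\eta A_i.
\]
Then $Z_I=\eta^{|I|}\Lambda_0(c_I+O_S(h))^w$, so we may take $\kappa=C\Lambda_0^{-2}$. Put $\mu_\alpha^0=\eta^{\min(\alpha_1+\alpha_2,\,l)}\Lambda_0$. Then $\bb_0=(\mu^0,(1,1),\eta^l\Lambda_0)$ is a box of excess $\eta^{-l}$.

For $z\in\R^{2n}$ define $\lambda(z)\in\mathfrak n^*$ by $\lambda(z)_I=\eta^{|I|}\Lambda_0c_I(z)$. There is $C_0\ge1$ with $|\lambda(z)_I|\le C_0\mu^0_I$. Put
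\[
\psi(\lambda)=\prod_{|I|\le N}\theta\Big(\frac{|\lambda_I|}{C_0\mu_I^0}\Big)\prod_{i=1,2}\Big(1-\theta\Big(\frac{4|\lambda_{I_i}|}{c_0\mu^0_{I_i}}\Big)\Big).
\]
This symbol is adapted to $\bb_0$ with $R=4C_0$, and $|\lambda_{I_i}|\gtrsim\mu^0_{I_i}$ on its support.

If $Y=\sum Y_IX_I/\mu_I^0$, then $Z(Y)$ has symbol $\lambda(z)(Y)+O(h)$, whose seminorms in $S$ grow at most linearly in $(Y_I)$. By Duhamel's formula $U(Y)=(e^{i\lambda(z)(Y)})^w+O(h)$, with a constant polynomial in $(Y_I)$. Hence $\Op(\psi)=(\psi\circ\lambda)^w+O(h)$.

Choose a real $\tilde\chi\in S$, equal to $1$ on $\supp\chi$ and supported in a fixed compact set, such that $|c_{I_1}|,|c_{I_2}|\ge c_0/2$ on its support. Then $\psi\circ\lambda=1$ on $\supp\tilde\chi$, so
\begin{equation}\label{insert}
\chi^w=\tilde\chi^w\Op(\psi)\chi^w+O(h).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{pair}(ii)]
The commutators of $A_i$ with $\chi^w$ and $\tilde\chi^w$ are bounded, so $\cE\lesssim\cN(\bb_0,\psi)+h$. Any $t$ in the definition of $\cA(\psi)$ satisfies $t^{I_i}\lesssim(\eta^l\Lambda_0)^{-1}$ for $i=1,2$. Taking a geometric mean, and using $t_1,t_2\le1$, gives $\cA(\psi)\lesssim(\eta^l\Lambda_0)^{-1/d}$. By Proposition~\ref{local},
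\[
\cE\lesssim\eta^{-l}\Lambda_0^{-\frac1{2d}+\eps}.
\]
Finally $\eta^{-l}=\Lambda_0^{3l/N}\le\Lambda_0^\eps$ for large $N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pair}(iii)]
Let $w(\alpha)=b_1\alpha_1+b_2\alpha_2$ be the linear function equal to $1$ on the segment, and write $w(I)=w(\alpha(I))$. Then $b_1,b_2>0$ and $b_1+b_2=1/d<1$. Write $I_i=iJ_i$. Then $J_i$ is a word with $w(J_i)=1-b_i$.

Choose $0<b_0\le\min(b_1,b_2)$ such that $w(\alpha)>1$ implies $w(\alpha)\ge1+b_0$, and take $l\ge1/b_0$. There are finitely many words $J$ with $w(J)<1$, all of length at most $l$. Since $(d,d)$ is interior to the segment, there is $d'<d$ such that each triangle with vertices $\alpha(I_1),\alpha(I_2),\alpha(J)$ contains $(d',d')$. Fix $\eps>0$ with $2\eps<\frac1{2d'}-\frac1{2d}$. We choose $N$ after all these constants.

\emph{Decomposition.} Let $\rho$ run over the dyadic numbers in $[\Lambda_0^{-1},1]$, and let $\rho_*$ be the smallest of them. Put
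\[
\mu_\alpha=\mu^0_\alpha\,\rho^{(1-w(\alpha))_+},\qquad\phi_\rho=\prod_{w(J)<1}\theta\Big(\frac{|\lambda_J|}{2C_0\mu_J}\Big).
\]
Let $\psi_\rho=\psi(\phi_\rho-\phi_{\rho/2})$ for $\rho>\rho_*$, and $\psi_{\rho_*}=\psi\phi_{\rho_*}$. Then $\psi=\sum_\rho\psi_\rho$. Define
\[
\delta_i=\min(1,\rho^{b_i}/\eta),\qquad\vartheta=\max(1,\eta^{-l}\rho^{b_0}),\qquad\Lambda=\rho\Lambda_0/\vartheta.
\]
There are two ranges of $\rho$.
\begin{itemize}
\item If $\rho^{b_0}\le\eta^l$, then $\vartheta=1$ and $\delta_i=\rho^{b_i}/\eta$.
\item Otherwise, for large $N$, we have $\rho\Lambda_0\ge\Lambda_0^{1/2}$ and $\eta^{-l-2}\le(\rho\Lambda_0)^\eps$.
\end{itemize}
In both ranges $\Lambda\ge1$.

We check that $(\mu,\delta,\Lambda)$ is a box of excess $\vartheta$. First, $\mu_\alpha\ge\eta^l\rho^{1-b_0}\Lambda_0\ge\Lambda$. The ratio $\mu_{\alpha+e_i}/\mu_\alpha$ is at most $\eta\rho^{-b_i}$ if $\alpha_1+\alpha_2<l$, and equals $1$ otherwise. This gives the first inequality in \eqref{boxineq}. It implies $\delta^\alpha\mu_\alpha\le\delta_1\delta_2\mu_{12}\le\rho\Lambda_0$, which is the third. Finally, $\mu_\alpha\mu_\beta/\mu_{\alpha+\beta}$ equals $\rho\Lambda_0$ if $w(\alpha+\beta)\le1$, and is at least $\eta^l\rho^{1-b_0}\Lambda_0$ otherwise. This gives the second. The symbol $\psi_\rho$ is adapted to this box, with all derivatives uniformly bounded.

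\emph{The estimate in one box.} Let $\rho>\rho_*$ and $\lambda\in\supp\psi_\rho$. There is a word $J$ with $w(J)<1$ and $|\lambda_J|\gtrsim\mu_J$. So for $I=I_1,I_2,J$,
\[
|\lambda_I|\gtrsim\eta^{|I|}\rho^{1-w(I)}\Lambda_0.
\]
Suppose that $t^I|\lambda_I|\le1$ for these three words, and put $\tilde t_i=\eta\rho^{-b_i}t_i$. Then $\tilde t^I\lesssim(\rho\Lambda_0)^{-1}$ for each of them, and so $\tilde t_1\tilde t_2\lesssim(\rho\Lambda_0)^{-1/d'}$. Thus $\cA(\psi_\rho)\lesssim\eta^{-2}\rho^{1/d}(\rho\Lambda_0)^{-1/d'}$.

Let $\tilde\psi$ be any symbol supported in $\supp\psi_\rho$ with bounded derivatives. In both ranges of $\rho$, Proposition~\ref{local} gives
\begin{equation}\label{annulus}
\norm{\ang{\delta_1Z_1}^{-1}\Op(\tilde\psi)\ang{\delta_2Z_2}^{-1}}\lesssim(\rho\Lambda_0)^{2\eps-\frac1{2d'}}.
\end{equation}
For $\rho=\rho_*$ this holds by Lemma~\ref{calc}(a).

\emph{Passage to the scale $\rho$ without loss.} Put
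\[
B_i=Z_{J_i}/\mu_{J_i}=\rho^{-b_i}(c_{J_i}+O_S(h))^w.
\]
Given $u_i$ with $\norm{\ang{A_i}u_i}\le1$, let
\[
v_1=(1+iB_1)^{-1}\tilde\chi^wu_1,\qquad v_2=(1+iB_2)^{-1}\chi^wu_2.
\]
Apply part (i) to $p_i$ and the symbol of $hB_i$, with $h\rho^{-b_i}\in[h,1]$ in place of $\sigma$. Their normalised bracket is $c_{I_i}+O(h)$, which is elliptic. This gives $\norm{v_i}\lesssim\rho^{b_i/2}$. Since $\rho^{b_i}[A_i,B_i]$ is bounded, also $\rho^{b_i}\norm{A_iv_i}\lesssim\rho^{b_i}+\norm{v_i}$. As $\delta_i\eta\le\rho^{b_i}$, we get
\begin{equation}\label{vi}
\norm{\ang{\delta_iZ_i}v_i}\lesssim\rho^{b_i/2}.
\end{equation}
Two applications of Lemma~\ref{calc}(c), and the bound $\norm{B_i}\lesssim\Lambda_0$, give
\[
(1-iB_1)\Op(\psi_\rho)(1+iB_2)=\Op(\tilde\psi)+O(\kappa\Lambda_0),
\]
with $\tilde\psi$ as in \eqref{annulus}. Here $\kappa\Lambda_0\lesssim\Lambda_0^{-1}$. By \eqref{annulus} and \eqref{vi},
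\[
|\ang{\Op(\psi_\rho)\chi^wu_2,\tilde\chi^wu_1}|\lesssim\rho^{\frac1{2d}}(\rho\Lambda_0)^{2\eps-\frac1{2d'}}=\Lambda_0^{-\frac1{2d}}(\rho\Lambda_0)^{2\eps+\frac1{2d}-\frac1{2d'}}.
\]
The last exponent is negative. Summing over $\rho$ and using \eqref{insert} completes the proof.
\end{proof}

\section{Optimality of Theorem~\ref{main}}

\begin{prop}\label{lower}
Let $z_0\in\Sigma$ with $\partial_\xi p(z_0)\ne0$. Let $b_1,b_2>0$ satisfy $b_1\alpha_1+b_2\alpha_2\ge1$ on $\Pi(z_0)$. Then there is a quasimode, localised to any given neighbourhood of $z_0$, with $\norm u_{L^2(H)}^2\gtrsim h^{b_1+b_2-1}$.
\end{prop}

The infimum of $b_1+b_2$ is $1/d(z_0)$, as one sees from a supporting line of $\Pi(z_0)$ at the diagonal. So this proves the second half of Theorem~\ref{main}. The infimum is attained if the diagonal meets a vertex or a compact edge. For example, with $\tau,\nu$ dual to $t,r$, the symbol $p=\tau-\nu^k-t^{j-1}\nu$ attains the bound of Theorem~\ref{endpoint} for finite $j,k$.

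\begin{proof}
If $d(z_0)=1$, then $Pu=0$ is microlocally an evolution equation in $r$. Solving it with coherent state data on $H$ gives $\norm u_{L^2(H)}\gtrsim1$. So let $d(z_0)>1$. We may then assume $b_1+b_2<1$. Put $\delta_i=h^{b_i}$ and $b=\min(b_1,b_2)$, and take $p_1,p_2,A_1,A_2$ as in Section~\ref{semi}.

\emph{Step 1: an almost invariant state.} We construct $v$, microlocalised at $z_0$, with
\begin{equation}\label{knapp}
\norm v=1,\qquad\norm{\delta_1A_1v}+\norm{\delta_2A_2v}\lesssim1.
\end{equation}
Use Section~\ref{calculus} with $Z_i=\delta_iA_i$, taking $N$ so large that $\kappa\lesssim h^{n+1}$. For $Y$ in a bounded subset of $\mathfrak g$ we have $Z(Y)=F_Y^w/h$, where $F_Y$ is linear in $Y$ and $O(h^b)$ in $S$. The hypothesis on $b_1,b_2$ gives $F_Y(z_0)=O(h|Y|)$.

Let $\varphi$ be the normalised Gaussian coherent state at $z_0$, and put $\cL Y=h^{-1/2}\nabla F_Y(z_0)$. By Egorov's theorem, $U(Y)\varphi$ is a wave packet of width $h^{1/2}$ centred at $\exp(H_{F_Y})z_0$. The distance of this point from $z_0$ is comparable to $h^{1/2}|\cL Y|$. Hence $\ang{U(Y)\varphi,\varphi}=O(\ang{\cL Y}^{-\infty})$.

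Replacing $F_Y$ by its first order Taylor polynomial at $z_0$ turns $U(Y)$ into a phase space translation. By Duhamel's formula this changes $U(Y)\varphi$ by $O(h^b\ang{\cL Y}^2)$. Combining the two estimates,
\begin{equation}\label{gauss}
\ang{U(Y)\varphi,\varphi}=e^{iF_Y(z_0)/h}e^{-|\cL Y|^2/4}+O(h^{b/2}\ang{\cL Y}^{-4n}).
\end{equation}
The map $\cL$ has at most $2n$ nonzero singular values $s_i$, each $O(h^{-1/2})$. Over any fixed ball about $0$, the integrals of $e^{-|\cL Y|^2/4}$ and of $\ang{\cL Y}^{-4n}$ are both comparable to $V=\prod\ang{s_i}^{-1}\gtrsim h^n$.

Put $v=\int k(Y)U(Y)\varphi\,dY$, where $k\in C_c^\infty(\mathfrak g)$ is nonnegative and $k(0)>0$. By \eqref{prod},
\[
\norm v^2=\int\tilde k(Y)\ang{U(Y)\varphi,\varphi}\,dY+O(\kappa),
\]
where $\tilde k\ge0$ is continuous and $\tilde k(0)>0$. If $\supp k$ is small, then $|F_Y(z_0)|\le h$ on $\supp\tilde k$. Taking real parts in \eqref{gauss} gives $\norm v^2\gtrsim V$.

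By \eqref{deriv} and an integration by parts, $Z_iv=\int k_i(Y)U(Y)\varphi\,dY+O(\kappa)$ with $k_i\in C_c^\infty$. The same computation gives $\norm{Z_iv}^2\lesssim V$. Normalising $v$ proves \eqref{knapp}.

\emph{Step 2: a solution concentrated near $H$.} Since $d(z_0)>1$, we have $\partial_\nu p(z_0)=0$. Choose coordinates $x=(t,\bar x)$, $\bar x=(y',r)$, centred at the base point of $z_0$, in which $\partial_\tau p(z_0)\neq0$. Near $z_0$ we have $p=e\cdot(\tau-a(t,\bar x,\bar\xi))$ with $e\ne0$. Extend $a$ to a real compactly supported symbol, and let $\cU(t)$ be the unitary propagator of $hD_t-a^w$. Put $f(t)=\cU(t)^{-1}v(t)$ and $\varrho=h/\delta_2$. By \eqref{knapp},
\[
\int\big(\delta_1^2\norm{f'(t)}^2+\varrho^{-2}\norm{r\,\cU(t)f(t)}^2\big)dt\lesssim1=\int\norm{f(t)}^2dt.
\]
Divide the $t$-axis into intervals of length $c_1\delta_1$, with $c_1$ small and fixed. The intervals in $|t|\le1$ on which $\int\norm f^2<h^2$ carry total mass $o(1)$. So there is an interval $J$, in any given neighbourhood of $0$, such that $\int_J\norm f^2\ge h^2$ and the integral on the left over $J$ is at most $C\int_J\norm f^2$. Here $C$ is independent of $c_1$.

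Rescale $f$ so that $\norm{f}^2$ has mean $1$ on $J$, and let $f_0$ be the mean of $f$ on $J$. Then $f_0$ is microlocalised near $(\bar x_0,\bar\xi_0)$. By Poincar\'e's inequality, $\norm{f-f_0}^2$ has mean $O(c_1^2)$ on $J$.

\emph{Step 3: moving the concentration onto $H$.} For $|s|\le C_1\varrho$ put $u_s(t)=\cU(t)e^{isD_r}f_0$. Let $G(s)$ be the mean over $J$ of $\norm{1_{r>0}u_s(t)}^2$. By Egorov's theorem $\cU(t)^{-1}r\,\cU(t)-r$ has symbol $O_S(|t|)$. Hence
\[
\norm{(r+s)\cU(t)e^{isD_r}f(t)}\le\norm{r\,\cU(t)f(t)}+C|ts|\norm{f(t)}.
\]
If $C_1$ is large and $c_1$ and $|t|$ are small, it follows that $G(C_1\varrho)\le1/4$ and $G(-C_1\varrho)\ge3/4$. So $|G'(s)|\gtrsim1/\varrho$ for some $s$.

We have $\partial_su_s=(i/h)\Theta_tu_s+O(h^\infty)$. Here $\Theta_t$ is the conjugate by $\cU(t)$ of a microlocal cutoff of $hD_r$, and is a self-adjoint pseudodifferential operator with Schwartz symbol. Only $1_{r>0}\Theta_t1_{r<0}$ contributes to $G'$. As an operator on $L^2_{y'}$, the kernel of $\Theta_t$ at $(r,r')$ is $O(h^{-1}\ang{(r-r')/h}^{-6})$. When $r$ and $r'$ have opposite signs, $|r|,|r'|\le|r-r'|$. By Schur's test, $|G'(s)|$ is at most $Ch^{-1}$ times the mean of $\norm{\ang{r/h}^{-2}u_s}^2$ over $J$, plus $O(h^\infty)$. Therefore
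\[
\int_J\norm{\ang{r/h}^{-2}u_s(t)}^2dt\gtrsim\delta_1h/\varrho=\delta_1\delta_2.
\]
Since $\int\ang{r/h}^{-2}dr=\pi h$, there is $r_0$ with
\[
\int_J\norm{u_s(t,\cdot,r_0)}_{L^2_{y'}}^2dt\gtrsim h^{-1}\delta_1\delta_2\ang{r_0/h}^2.
\]
The left side is $O(h^{-1})$ by localisation, so $r_0=O(h^{1/2})$. Let $\beta(t)$ be a fixed cutoff of small support, equal to $1$ on $J$, and put
\[
g=\ang{r_0/h}^{-1}\beta(t)\,u_s(t,y',r+r_0).
\]
Translation by $r_0$ changes $P$ by $O(|r_0|)$. So $\norm g\lesssim1$, $\norm{Pg}\lesssim h$ and $\norm g^2_{L^2(H)}\gtrsim\delta_1\delta_2/h$. Finally let $g_0$ be any quasimode localised near $z_0$, such as the normalisation of $\beta u_0$, and let $C\ge1+2\norm g$. One of $Cg_0$ and $Cg_0+g$, after normalisation, is the required quasimode.
\end{proof}

It remains to show that Corollary~\ref{Lq} is attained. Use the coordinates of Step 2 at the given point. The projected bicharacteristic $\bar x(t)$ through it has $r$-component $O(|t|^j)$. Put $T=h^{1/(2j-1)}$, so that $T^j=(hT)^{1/2}$. Let $f$ be normalised, with semiclassical Fourier transform a nonnegative bump of radius $(h/T)^{1/2}$ centred at $\bar\xi_0$.

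The usual parametrix \cite[Chapter 10]{Zw} represents $\cU(t)f$ with a phase $\phi(t,\bar x,\bar\xi)$ satisfying $\partial_{\bar\xi}\phi(t,\bar x(t),\bar\xi_0)=0$ and $\partial^2_{\bar\xi}\phi=O(|t|)$, and with amplitude $1+O(|t|+h)$. On the tube
\[
|t|\le cT,\qquad|\bar x-\bar x(t)|\le c(hT)^{1/2},
\]
the phase therefore varies by $O(ch)$ over the support of the bump. For small $c$ this gives $|\cU(t)f|\gtrsim(hT)^{-(n-1)/4}$ on the tube. The tube meets $H$ in a set of measure at least $c'T(hT)^{(n-2)/2}$. Hence the normalisation $u$ of $\beta(t)\cU(t)f$ is a quasimode with
\[
\norm u_{L^q(H)}\gtrsim(hT)^{-\frac{n-1}4}\big(T(hT)^{\frac{n-2}2}\big)^{\frac1q}=h^{-\frac1{2j-1}\left(\frac{(n-1)j}2-\frac{(n-2)j+1}q\right)}.
\]

\end{document}
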